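\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Kbar}{\overline K}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cH}{\mathcal H}
\newcommand{\fD}{\mathfrak D}
\newcommand{\an}{\mathrm{an}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}

\title{Hodge--Tate sections of hyperbolic curves are geometric}
\author{Claude}
\date{Autonomous unpublished manuscript}

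\begin{document}

\begin{abstract}
Let $X$ be a proper hyperbolic curve over a $p$-adic field whose residue field is perfect but may be infinite, and let $s$ be a Galois section of the \'etale, or geometrically pro-$p$, fundamental group of $X$. Grothendieck's section conjecture is false in this generality. We show that $s$ comes from a rational point if and only if it is \emph{Hodge--Tate}. This is also equivalent to a sharp growth condition: the neighbourhoods of $s$ of level $p^n$ have points over fields whose differents may be \emph{unbounded}, but grow more slowly than $p^n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $K$ is a field of characteristic $0$, complete for a discrete valuation, whose residue field $k$ is perfect of characteristic $p>0$. Put $G=\Gal(\Kbar/K)$, and normalize the valuation by $v(p)=1$. For a finite extension $L/K$, let $d(L)=v(\fD_{L/K})$ be the valuation of the different.

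Let $X$ be a smooth, projective, geometrically connected curve over $K$ of genus at least $2$, and let $\Sigma$ be any set of primes containing $p$. Replacing $\pi_1(X_{\Kbar})$ by its maximal pro-$\Sigma$ quotient $\Delta$, we get an exact sequence
\[ 1\to \Delta\to \Pi\to G\to 1. \]
A \emph{section} is a continuous splitting $s\colon G\to\Pi$. It is \emph{geometric} if $s(G)$ is a decomposition group of a point of $X(K)$. A \emph{neighbourhood} of $s$ is the finite \'etale cover $Y\to X$ attached to an open subgroup $\Pi_Y$ containing $s(G)$. The maximal abelian pro-$p$ quotient $T_Y$ of $\Delta_Y=\Delta\cap\Pi_Y$ is the Tate module of the Jacobian $J_Y$. The map
\[ \kappa\colon \Pi_Y\to T_Y,\qquad \gamma\, s(\sigma)\mapsto \text{the image of }\gamma \qquad (\gamma\in\Delta_Y,\ \sigma\in G) \]
is a cocycle. We write $Y_n$ for the neighbourhood attached to $\kappa^{-1}(p^nT_Y)$.

\begin{defn}\label{defn: HT}
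Let $Y$ be a neighbourhood of $s$, let $L/K$ be finite, and let $y\in Y(L)$. Composing the induced map $\Gal(\Kbar/L)\to\Pi_Y$ with $\kappa$ gives a class in $H^1(L,T_Y)$, hence an extension of Galois representations
\[ 0\to T_Y[1/p]\to E_y\to \Qp\to 0. \]
We call $s$ Hodge--Tate (resp.\ de Rham) if all the $E_y$, for all $Y$, are Hodge--Tate (resp.\ de Rham).
\end{defn}

Grothendieck conjectured that over a number field every section of the \'etale fundamental group comes from a unique rational point. The analogue over local fields was recently established (Pop and Stix \cite{PS17} had earlier shown that every section comes from a valuation).

\begin{thm}\label{thm: known}
Suppose $K$ is finite over $\Qp$.
\begin{enumerate}
\item {\rm (\cite[Thm.\ 19.1]{Moc99})} Distinct points of $X(K)$ give sections which are not conjugate under $\Delta$.
\item {\rm (\cite{OAI26})} If $\Sigma$ contains all primes, then every section is geometric.
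\end{enumerate}
\end{thm}

Neither hypothesis in (2) can be dropped. If $k$ is algebraically closed, then $G$ has cohomological dimension $1$, so every curve has a section. This includes curves without rational points, such as $x^4+\varpi y^4+\varpi^2z^4=0$ for a uniformizer $\varpi$. Concerning $\Sigma$, one has the following result of Hoshi.

\begin{thm}[\cite{Hos10}]
For $\Sigma=\{p\}$, non-geometric sections exist on certain curves over finite extensions of $\Qp$, for suitable $p$.
\end{thm}

This leaves the problem of finding the correct form of the conjecture.

\begin{question}
For arbitrary $K$ and $\Sigma$ as above, which sections are geometric?
\end{question}

The earlier answers known to us concern finite $k$. In that case the sets $Y(K)$ are compact, so $s$ is geometric as soon as every neighbourhood has a rational point \cite[Prop.\ 2.8]{Tam97}. Points over tamely ramified extensions appear in Mochizuki's work \cite{Moc99} and in Sa\"\i di's theory of good sections \cite{Sai10}, and Sa\"\i di \cite{Sai19} gave a criterion in terms of cuspidalisation. The result closest to ours is due to Bresciani \cite[Thm.\ 1.5]{Bre}. Using Scanlon's work on the Tate--Voloch conjecture, he shows for finite $k$ that a section is geometric if all its neighbourhoods have index prime to $p$, and he gives a pro-$p$ refinement. Our theorem answers the question for every $k$.

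\begin{thm}\label{thm intro}
The following are equivalent for a section $s$.
\begin{enumerate}
\item $s$ is geometric.
\item $s$ is de Rham.
\item $s$ is Hodge--Tate.
\item For every neighbourhood $Y$,
\[ \sup\{\, n-d(L) : n\ge 0,\ L/K \text{ finite},\ Y_n(L)\ne\emptyset \,\}=\infty. \]
\end{enumerate}
When they hold, $s$ comes from a unique point of $X(K)$.
\end{thm}

For pro-$p$ sections, condition (4) can be tested on a single tower.

\begin{cor}\label{cor intro}
Let $\Sigma=\{p\}$, and let $X^{(n)}$ be the neighbourhood attached to $\Phi^n(\Delta)\,s(G)$, where $\Phi^n(\Delta)$ is the $n$-th iterated Frattini subgroup. Suppose $X^{(n)}$ has a point over a finite extension $L_n$ of $K$. If $n-d(L_n)$ is not bounded above, then $s$ is geometric.
\end{cor}

The rate in (4) is optimal. Indeed, for any section, a point $y\in Y(L)$ lifts to $Y_n$ over the field cut out by the lattice of $E_y$ modulo $p^n$, and by Sen's theorem \cite{Sen72} the different of that field has valuation at most $n+O(1)$. In comparison, a point of degree prime to $p$ has $d(L)<1$. Since $d(L)\le v([L:K])+1$, the theorem also shows that a non-geometric section has a neighbourhood $Y$ for which the index of $Y_n$ has valuation at least $n-O(1)$.

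For finite $k$, the de Rham classes in $H^1(K,T_Y[1/p])$ are spanned by points of $J_Y$ \cite{BK90}, which links (2) with Bresciani's condition. For infinite $k$ this link is lost. Suppose $k$ is algebraically closed and $J_Y$ has good ordinary reduction. Then $T_Y$ contains $\Zp(1)$, and the Kummer class of $\varpi$ gives an extension which is semi-stable but not crystalline, so it is not in the span of the points. We therefore do not start by producing points on Jacobians. Instead we measure, at each Berkovich point of the tower of neighbourhoods, how far the logarithm of the cyclotomic character is from being a coboundary. If $s$ is Hodge--Tate, this distance is positive at some point, and we prove that such a point is rational.

We do not reprove Theorem \ref{thm: known}(2), since we do not show that any section is automatically Hodge--Tate. Affine curves are treated in Corollary \ref{cor: affine}. For imperfect residue fields we only obtain a criterion with bounded ramification, Corollary \ref{cor: imperfect}.

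\medskip
\textbf{Notations}: Put $|x|=p^{-v(x)}$. A \emph{valued field} is an extension $F$ of $K$ which is complete for a real absolute value extending that of $K$. We write $G_F$ for its absolute Galois group and $C_F$ for its completed algebraic closure, and put $C=C_K$. We always choose a $K$-embedding $C\to C_F$, hence a map $G_F\to G$. Let $\chi$ be the $p$-adic cyclotomic character and $\ell=\log\chi\colon G\to\Zp$; we also view $\ell$ as a function on $G_F$ and on $\Pi$. Group cohomology is continuous cohomology.

We write $Y^{\an}$ for the Berkovich space of $Y$ and $\cH(\xi)$ for the completed residue field at $\xi\in Y^{\an}$. A point is \emph{of type $1$} if it is in the image of $Y(C)$. Affinoid means strictly affinoid. A section $s$ is fixed, and limits indexed by $Y$ run over its neighbourhoods. Thus $s$ is geometric if and only if $\varprojlim Y(K)\neq\emptyset$.

\section{Ramification and Hodge--Tate theory}

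This section collects the results we quote, and sets up the invariant on which the proof is based.

\subsection{Galois cohomology of valued fields}

\begin{thm}\label{thm: ATF}
Let $F$ be a valued field, and let $L/K$ be finite.
\begin{enumerate}
\item {\rm (\cite{Ax70})} If $x\in\overline F$ and $|\sigma x-x|\le r$ for all $\sigma\in G_F$, then $|x-a|\le p^2r$ for some $a\in F$. For a closed subgroup $H\subset G_F$, the field $C_F^H$ is the closure of $\overline F{}^H$.
\item {\rm (\cite[\S 3.3]{Tat67})} We have $H^0(G_L,C(1))=H^1(G_L,C(1))=0$, and the class of $\ell$ is an $L$-basis of $H^1(G_L,C)$.
\item {\rm (\cite[Thm.\ 1$'$ and \S 2]{Fon82})} There are a principal fractional ideal $\mathfrak a$ of $\cO_{\Kbar}$ and a $G$-equivariant $\cO_{\Kbar}$-linear isomorphism $\Omega_{\cO_{\Kbar}/\cO_K}\simeq(\Kbar/\mathfrak a)(1)$. If $\cO_L=\cO_K[\alpha]$, then the annihilator of $d\alpha$ in this module is $\fD_{L/K}\cO_{\Kbar}$.
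\end{enumerate}
\end{thm}

By (2), the coboundary map from $C(1)$ to the Banach space of cocycles is bijective, so its inverse is bounded. Up to an equivalent norm, every $K$-Banach space $W$ has an orthonormal basis. Arguing coordinate by coordinate, we get
\begin{equation}\label{eq: tate banach}
H^1(G,W\widehat\otimes_K C(1))=0.
\end{equation}

\subsection{The invariant $\delta$}

Whenever $G$ or $G_F$ acts on a $\Qp$-algebra, we define a second, affine, action by
\[ \sigma\star e=\sigma e-\ell(\sigma). \]
Let $F$ be a valued field. For $K'/K$ finite, $F\otimes_KK'$ is a finite product of valued fields, and we give it the maximum norm. This defines a norm on $F\otimes_K\Kbar$, on which $G$ acts isometrically through the second factor.

\begin{defn}
We put
\[ \delta(F)=\inf_{e\in F\otimes_K\Kbar}\ \sup_{\sigma\in G}\ \|\sigma\star e-e\|\ \in[0,1]. \]
\end{defn}

\begin{lemma}\label{lem: delta}
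Let $F\subset F'$ be valued fields.
\begin{enumerate}
\item We have $\delta(F')\le\delta(F)$. If $F$ is the completion of a filtered union of valued fields $F_i$, then $\delta(F)=\inf_i\delta(F_i)$.
\item Let $R\colon F'\to F$ be $F$-linear with $R(1)=1$, and suppose $R\otimes 1$ has norm at most $A$ on $F'\otimes_K\Kbar$. Then $\delta(F)\le A\,\delta(F')$. In particular, $\delta(F')=\delta(F)$ if $[F':F]$ is finite and prime to $p$.
\item $\delta(F)$ is the infimum of $\sup_{\sigma\in G_F}|\sigma\star e-e|$, as $e$ runs over the closure of $F\Kbar$ in $C_F$.
\item If $C_F(1)^{G_F}\neq0$, then $\delta(F)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because the supremum in the definition is a continuous function of $e$. For (2), note that $R\otimes1$ commutes with $\star$; in the special case take $R=[F':F]^{-1}\Tr_{F'/F}$.

(3) The multiplication map $F\otimes_K\Kbar\to F\Kbar$ is $G_F$-equivariant of norm $1$, so the infimum is at most $\delta(F)$. Conversely, let $r>0$ and let $e\in F\Kbar$ satisfy $|\sigma\star e-e|\le r$ for all $\sigma\in G_F$. Choose $K'/K$ finite Galois such that $e\in FK'$ and $|\ell|\le r$ on $G_{K'}$. Then $\star$ induces an action of $\Gal(K'/K)$ on the quotient of $F\otimes_KK'$ by its closed ball of radius $r$. This action permutes the factors transitively, and the stabilizer of the factor coming from $FK'$ is the image of $G_F$. Hence the class of $e$ in that factor extends to a fixed element of the product, and $\delta(F)\le r$.

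(4) Let $b\in C_F^\times$ satisfy $\sigma b=\chi(\sigma)^{-1}b$, and choose $a\in\overline F$ with $|b/a-1|<1$. Then $-\log(b/a)$ is fixed under $\star$ by the open subgroup $G_{F(a)}$. The average $e$ of its finite $\star$-orbit is fixed under $\star$ by $G_F$. Since $\ell$ vanishes on $\Gal(\overline F/F\Kbar)$, Theorem \ref{thm: ATF}(1) puts $e$ in the closure of $F\Kbar$. Now apply (3).
\end{proof}

For algebraic extensions, the next lemma says that $\delta$ detects deep ramification in the sense of Coates and Greenberg \cite{CG96}; compare also \cite{IZ99}.

\begin{lemma}\label{lem: different}
We have $\delta(K)>0$, and for every finite $L/K$,
\[ \delta(K)\,p^{-d(L)}\le\delta(L)\le p^{2-d(L)}. \]
\end{lemma}

\begin{proof}
If $\delta(K)=0$, there are $e_n\in\Kbar$ whose coboundaries converge uniformly to $\ell$. By Theorem \ref{thm: ATF}(1), they form a Cauchy sequence in the Banach space $C/K$. The limit has coboundary $\ell$, which contradicts Theorem \ref{thm: ATF}(2).

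Since $\fD_{L/K}\subset\Tr(\cO_L)\cO_L$, there is $a\in\cO_L$ with $|\Tr(a)|\ge p^{-d(L)}$. Lemma \ref{lem: delta}(2) with $R(x)=\Tr(ax)/\Tr(a)$ gives the lower bound.

For the upper bound we may assume $d(L)\ge2$. As $k$ is perfect, $\cO_L=\cO_K[\alpha]$ for some $\alpha$. The form $d\alpha$ is fixed by $G_L$, so Theorem \ref{thm: ATF}(3) gives $\beta\in\Kbar{}^\times$ such that
\[ |\chi(\sigma)\,\sigma\beta/\beta-1|\le p^{-d(L)}\qquad(\sigma\in G_L). \]
Extend $\log$ to a $G$-equivariant homomorphism on $\Kbar{}^\times$ by letting it kill $p$ and the Teichm\"uller elements, and put $e=-\log\beta$. Then $\sigma\star e-e=-\log(\chi(\sigma)\sigma\beta/\beta)$ has absolute value at most $p^{-d(L)}$. We conclude by Lemma \ref{lem: delta}(3).
\end{proof}

\begin{cor}\label{cor: compositum}
Let $M_1,M_2\subset C$ be valued fields with $\delta(M_i)>0$. Then the closure $M$ of $M_1M_2$ has $\delta(M)>0$.
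\end{cor}

\begin{proof}
A valued field $F\subset C$ has $C_F=C$, so by Theorem \ref{thm: ATF}(1) it equals $C^{G_F}$ and is the closure of $F\cap\Kbar$. By Lemmas \ref{lem: delta}(1) and \ref{lem: different}, $\delta(F)>0$ if and only if $d(L)$ is bounded as $L$ runs over the finite extensions of $K$ in $F$. It remains to recall that $d(L_1L_2)\le d(L_1)+d(L_2)$.
\end{proof}

\subsection{Functions on the universal cover}

We use the pro-\'etale site of \cite{Sch13a}, with its completed structure sheaves $\hO^+\subset\hO$. Recall that $\hO^+/p^n=\cO^+/p^n$. As usual, for a rigid space $U$ over $K$ we do not distinguish between $U_C$ and the pro-\'etale cover $U_{\Kbar}$, which have the same cohomology with these coefficients. The Kummer class of a unit $z$ is denoted by $[z]$.

\begin{thm}[{\cite[Thm.\ 5.1]{Sch13a}, \cite[Thm.\ 3.20, Prop.\ 3.23, Lem.\ 3.24]{Sch13b}}]\label{thm: Scholze}
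Let $Y$ be a neighbourhood of $s$.
\begin{enumerate}
\item The cokernel of $\cO_C/p^n\to H^0(Y_C,\cO^+/p^n)$ is killed by the maximal ideal of $\cO_C$, and $H^1(Y_C,\hO)=\Hom_{\Zp}(T_Y,C)$.
\item Let $U$ be a smooth affinoid over an algebraically closed valued field. Then $H^0(U,\hO)=\cO(U)$, and there is a functorial $\cO(U)$-linear isomorphism $H^1(U,\hO(1))\simeq\Omega^1(U)$ which sends $[z]$ to $dz/z$.
\item The maps in {\rm (2)} give a $G$-equivariant exact sequence
\[ 0\to H^1(Y,\cO)\otimes C(1)\to\Hom(T_Y,C(1))\to H^0(Y,\Omega^1)\otimes C\to0. \]
\end{enumerate}
\end{thm}

Let $\wt X=\varprojlim Y_{\Kbar}$. It is a Galois pro-\'etale cover of each neighbourhood $Y$, with group $\Pi_Y$. For an affinoid $U\subset Y$, let $\wt U$ be its preimage in $\wt X$, and put $A(U)=\hO(\wt U)$. We write $\|u\|\le p^{-n}$ to mean $u\in p^n\hO^+(\wt U)$. The group $\Pi_Y$ acts continuously on $A(U)$, preserving these conditions, and
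\[ A(U)^{\Delta_Y}=\cO(U_C)=\cO(U)\widehat\otimes_KC. \]
The Cartan--Leray map $H^1(\Delta_Y,A(U)(1))\to H^1(U_C,\hO(1))$ is injective and $\cO(U_C)$-linear.

Let $F$ be a valued field, let $y\in U(F)$, and let $\wt y\in\wt X(C_F)=\varprojlim Y'(C_F)$ be a lift of $y$. It determines a homomorphism $\rho\colon G_F\to\Pi_Y$ over $G$, and evaluation at $\wt y$ satisfies
\begin{equation}\label{eq: eval}
\sigma\bigl(u(\wt y)\bigr)=(\rho(\sigma)u)(\wt y)\qquad(u\in A(U),\ \sigma\in G_F).
\end{equation}
If the image of $\wt y$ in a neighbourhood $Y'$ is $F$-rational, then $\rho(G_F)\subset\Pi_{Y'}$.

In the next two lemmas, $\{U_j\}$ is a finite affinoid cover of a neighbourhood $Y$.

\begin{lemma}\label{lem: constant}
Let $w_j\in A(U_j)$ satisfy $\|w_i-w_j\|\le p^{-n}$ over $U_i\cap U_j$. Then there is $w\in C$ with $\|w_j-w\|\le p^{1-n}$ for all $j$. In particular, $\hO(\wt X)=C$.
\end{lemma}

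\begin{proof}
After multiplying by a power of $p$, we may assume $n\ge1$ and $\|w_j\|\le1$. The $w_j$ glue to a section of $\cO^+/p^n$ over $\wt X$. By \cite[Lem.\ 3.16]{Sch13a} it comes from $Y'_C$ for some neighbourhood $Y'$, so $p$ times this section is constant by Theorem \ref{thm: Scholze}(1).
\end{proof}

\begin{lemma}\label{lem: split}
Let $g_{ij}\in\cO(U_i\cap U_j)$ be a \v Cech cocycle. Then there are $u_j\in A(U_j)$, a $G$-equivariant linear map $\lambda\colon T_Y\to C$ and $a\in K$ such that
\[ u_i-u_j=g_{ij},\qquad \pi u_j-u_j=\lambda(\kappa(\pi))+a\,\ell(\pi)\quad(\pi\in\Pi_Y). \]
\end{lemma}

\begin{proof}
By Theorem \ref{thm: Scholze}(1), every class in $H^1(Y_C,\hO)$ vanishes on $\wt X$. So $g_{ij}=u_i-u_j$ for some $u_j\in A(U_j)$. Since $g_{ij}$ is fixed by $\Pi_Y$, the functions $\pi u_j-u_j$ glue to an element $\phi(\pi)\in\hO(\wt X)=C$, and $\phi$ is a continuous cocycle. Its restriction to $\Delta_Y$ is a homomorphism, which factors through an equivariant map $\lambda\colon T_Y\to C$. By Theorem \ref{thm: ATF}(2), after subtracting one constant from all the $u_j$ we have $\phi\circ s=a\ell$ with $a\in K$. Then $\phi(\gamma s(\sigma))=\lambda(\gamma)+a\ell(\sigma)$.
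\end{proof}

\subsection{The invariant $\delta$ on a Berkovich curve}

For $r>0$, put
\[ B_Y(r)=\{\xi\in Y^{\an}:\delta(\cH(\xi))\ge r\}. \]
By Lemma \ref{lem: delta}(1), a map of neighbourhoods $Y'\to Y$ sends $B_{Y'}(r)$ into $B_Y(r)$.

\begin{lemma}\label{lem: closed}
If $\xi\notin B_Y(r)$, there are $r'<r$, an affinoid neighbourhood $U$ of $\xi$ and $e\in\cO(U)\otimes_K\Kbar$ such that $|\sigma\star e-e|<r'$ on $U_C$ for all $\sigma\in G$. In particular, $B_Y(r)$ is compact.
\end{lemma}

\begin{proof}
Take $\delta(\cH(\xi))<r'<r$. The local ring at $\xi$ has dense image in $\cH(\xi)$. So there are an affinoid neighbourhood $U$, a finite Galois $K'/K$ and $e\in\cO(U)\otimes_KK'$ for which the inequalities hold above $\xi$. Enlarge $K'$ so that $|\ell|<r'$ on $G_{K'}$; then each inequality depends only on the image of $\sigma$ in $\Gal(K'/K)$. The locus in $U_{K'}$ where one of these finitely many inequalities fails is compact, and we shrink $U$ to avoid its image. Now $U$ is disjoint from $B_Y(r)$, so $B_Y(r)$ is closed in the compact space $Y^{\an}$.
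\end{proof}

\begin{lemma}\label{lem: glue}
Suppose $B_Y(p^{-n})=\emptyset$. Then there are a finite affinoid cover $\{U_j\}$ of $Y$, functions $e_j\in\cO(U_j)\otimes_K\Kbar$ and a cocycle $g_{ij}\in\cO(U_i\cap U_j)$ such that
\[ \|\sigma\star e_j-e_j\|\le p^{-n}\quad(\sigma\in G),\qquad \|e_i-e_j-g_{ij}\|\le p^{3-n}. \]
\end{lemma}

\begin{proof}
Lemma \ref{lem: closed} gives an open cover $\{V_j\}$ of $Y^{\an}$ and functions $e_j$ satisfying the first inequality. Let $\xi\in V_i\cap V_j$, put $F=\cH(\xi)$, and let $h\in F\otimes_KK'$ be the value of $e_i-e_j$, with $K'/K$ finite Galois. We have $\|\sigma h-h\|\le p^{-n}$ for all $\sigma\in G$. By Theorem \ref{thm: ATF}(1), one component of $h$ is within $p^{2-n}$ of an element of $F$. Since $G$ permutes the factors transitively, all components are within $p^{2-n}$ of that element. Hence near $\xi$ there is an analytic function $g$, defined over $K$, with $|e_i-e_j-g|<p^{3-n}$.

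Let $\mathcal N\subset\cO_{Y^{\an}}$ be the sheaf of functions with $|f|<p^{3-n}$ at every point. The local functions $g$ glue to sections $\bar g_{ij}$ of $\cO/\mathcal N$ over $V_i\cap V_j$, and these form a cocycle. The compact space $Y^{\an}$ has topological dimension at most $1$ \cite[Prop.\ 1.2.18]{Ber93}, so $H^2(Y^{\an},\mathcal N)=0$. Therefore, after refining the cover, $\bar g_{ij}$ lifts to a cocycle $g_{ij}$ with values in $\cO$. Finally we pass to a finite refinement by affinoids.
\end{proof}

\section{Hodge--Tate sections and rational points}

We will obtain Theorem \ref{thm intro} from the following dichotomy.

\begin{thm}\label{thm main}
Exactly one of the following holds.
\begin{enumerate}
\item[(A)] The set $\varprojlim Y(K)$ has exactly one element.
\item[(B)] There are a neighbourhood $Y$ and a constant $c$ such that, for every finite $L/K$, none of the $E_y$ with $y\in Y(L)$ is Hodge--Tate, and
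\[ Y_n(L)\neq\emptyset\ \Longrightarrow\ d(L)\ge n-c. \]
\end{enumerate}
\end{thm}

\begin{proof}
Taking $L=K$ in (B), we see that the two cases exclude each other. Fix an integer $m$ with $p^{4-m}<\delta(K)$. If all the compact sets $B_Y(p^{-m})$ are nonempty, then so is their inverse limit, and (A) follows from Proposition \ref{prop: rational} below.

Suppose now that $B_Y(p^{-m})=\emptyset$ for some $Y$. Take $U_j$, $e_j$, $g_{ij}$ as in Lemma \ref{lem: glue}, and then $u_j$, $\lambda$, $a$ as in Lemma \ref{lem: split}. We claim that $a\ne0$.

If $a=0$, then $u_j$ is fixed by $s(G)$. The functions $w_j=e_j-u_j$ then satisfy
\[ \|s(\sigma)w_j-w_j-\ell(\sigma)\|\le p^{-m},\qquad \|w_i-w_j\|\le p^{3-m}. \]
Lemma \ref{lem: constant} gives $w\in C$ with $\|w_j-w\|\le p^{4-m}$. Thus $|\sigma\star w-w|\le p^{4-m}$ for all $\sigma\in G$. By Lemma \ref{lem: delta}(3) this contradicts the choice of $m$, and the claim follows.

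Dividing $u_j$ and $\lambda$ by $a$, we may assume that
\[ \pi u_j-u_j=\lambda(\kappa(\pi))+\ell(\pi)\qquad(\pi\in\Pi_Y). \]
Let $n\ge0$, and take a point of $Y_n(L)$. Let $y\in U_j(L)$ be its image in $Y$, let $\wt y\in\wt X(C)$ be a lift of the given point, and let $\rho\colon G_L\to\Pi_{Y_n}$ be the associated homomorphism. By \eqref{eq: eval}, the element $e=u_j(\wt y)\in C$ satisfies
\begin{equation}\label{eq: key}
\sigma e-e-\ell(\sigma)=\lambda(\kappa\rho(\sigma))\qquad(\sigma\in G_L).
\end{equation}

Take first $n=0$. If $E_y$ were Hodge--Tate, the extension defining it would split after tensoring with $C$, so $\lambda\kappa\rho$ would be a coboundary. By \eqref{eq: key}, $\ell$ would be a coboundary on $G_L$, contrary to Theorem \ref{thm: ATF}(2).

For general $n$, the cocycle $\kappa\rho$ takes values in $p^nT_Y$. Choose $c$ such that $|\lambda|\le p^c\delta(K)$ on $T_Y$. Then Lemma \ref{lem: different}, Lemma \ref{lem: delta}(3) and \eqref{eq: key} give
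\[ \delta(K)\,p^{-d(L)}\le\delta(L)\le\delta(K)\,p^{c-n}. \]
So $d(L)\ge n-c$, and (B) holds.
\end{proof}

\begin{prop}\label{prop: rational}
Let $r>0$ and $(\xi_Y)\in\varprojlim B_Y(r)$. Then every $\xi_Y$ is a $K$-rational point, and $(\xi_Y)$ is the only element of $\varprojlim Y(K)$.
\end{prop}

The proof needs three lemmas.

\begin{lemma}\label{lem: kummer}
Let $F\supset C$ be a valued field, and let $z\in F\setminus C$. Suppose $F$ is finite over the closure of $C(z)$. Then $[z]\ne0$ in $H^1(G_F,C_F(1))$.
\end{lemma}

\begin{proof}
Restriction to an open subgroup is injective on cohomology with these coefficients, so we may assume that $C(z)$ is dense in $F$. Write $t$ for $z$ viewed as an element of $C'=C_F$. As $C$ is closed in $C'$, there is $\epsilon\in C'^\times$ with $|\epsilon|<|t-x|$ for all $x\in C$. Let $F_1$ be the completion of $C'(w)$ for the Gauss norm. We have $|t+\epsilon w-x|=|t-x|$ for all $x\in C$, so $z\mapsto t+\epsilon w$ defines an isometric $C$-embedding $F\to F_1$. By Theorem \ref{thm: Scholze}(2), applied to the circle $|w|=1$ over $C'$,
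\[ [t+\epsilon w]=\frac{\epsilon w}{t+\epsilon w}\,[w]\quad\text{in } H^1(G_{F_1},C_{F_1}(1)). \]
It is therefore enough to show that $[w]\neq0$.

Identify $\Zp(1)$ with $\Zp$, so that the Kummer cocycle of $w$ is a surjective homomorphism $\psi\colon G_{F_1}\to\Zp$. Suppose $\psi(\sigma)=\sigma u-u$ with $u\in C_{F_1}$. By Theorem \ref{thm: ATF}(1), $u$ lies in the completion of $F_1(w^{1/p^\infty})$. This field has the orthonormal basis $w^\alpha$, $\alpha\in\Z[1/p]\cap[0,1)$, over $F_1$, and $\sigma u$ and $u$ have the same coefficient of $w^0$. Hence $\psi=0$, which is absurd.
\end{proof}

The next lemma is where the hypothesis on the genus is used. It is in the spirit of Raynaud's finiteness theorem for $p$-divisible unramified points on a curve \cite{Ray83}, and of He's criterion for residue fields of a tower to be perfectoid \cite{He}; we use neither result.

\begin{lemma}\label{lem: type one}
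Let $r>0$ and $(\xi_Y)\in\varprojlim B_Y(r)$. Then $\xi_X$ is of type $1$.
\end{lemma}

\begin{proof}
Suppose $\xi=\xi_X$ is not of type $1$. Put $F=\cH(\xi)$, and let $M$ be the completion of $\bigcup_Y\cH(\xi_Y)$. Then $C_M=C_F$, and $\delta(M)\ge r$ by Lemma \ref{lem: delta}(1). The system $(\xi_Y)$ defines a point $\wt\xi\in\wt X(C_F)$, and the associated map $\rho\colon G_F\to\Pi$ sends $G_M$ into $\bigcap_Y\Pi_Y=s(G)$. Thus $\kappa\rho\colon G_F\to T_X$ vanishes on $G_M$.

By Theorems \ref{thm: Scholze}(3) and \ref{thm: ATF}(2), we have $\Hom_G(T_X,C(1))\simeq H^0(X,\Omega^1)$. Choose linearly independent forms $\omega_1,\omega_2$, corresponding to $\lambda_1,\lambda_2$. The rational function $f=\omega_1/\omega_2$ is nonconstant. Since $\xi$ lies over the generic point of $X$, it has an affinoid neighbourhood $U$ on which $f$ is a unit and $\omega_2=h\,df/f$ for a unit $h$.

Consider the equivariant homomorphism
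\[ \lambda=\lambda_1-f\lambda_2\colon T_X\to\cO(U_C)(1). \]
Its class in $H^1(U_C,\hO(1))=\Omega^1(U_C)$ is $\omega_1-f\omega_2=0$. So there is $b\in A(U)(1)$ with $\gamma b-b=\lambda(\gamma)$ for all $\gamma\in\Delta$. The cocycle $\pi\mapsto\pi b-b-\lambda(\kappa(\pi))$ vanishes on $\Delta$, hence comes from a cocycle of $G$ with values in $\cO(U)\widehat\otimes_KC(1)$. By \eqref{eq: tate banach}, we can modify $b$ so that this cocycle is zero. Evaluating at $\wt\xi$, we find that $\beta=b(\wt\xi)\in C_F(1)$ satisfies
\begin{equation}\label{eq: beta}
\sigma\beta-\beta=\lambda_1(\kappa\rho(\sigma))-f(\xi)\,\lambda_2(\kappa\rho(\sigma))\qquad(\sigma\in G_F).
\end{equation}
In particular $\beta$ is fixed by $G_M$. Since $\delta(M)>0$, Lemma \ref{lem: delta}(4) gives $\beta=0$.

The map $f\colon X\to\mathbb P^1$ is finite and $\xi$ is not of type $1$, so $f(\xi)\notin C$. But $\lambda_1$ and $\lambda_2$ take values in $C(1)$. So \eqref{eq: beta} with $\beta=0$ forces $\lambda_2\kappa\rho=0$.

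Let $F'$ be the closure of $F\Kbar$ in $C_F$. It is the completed residue field of a point of $U_C$, and it is finite over the closure of $C(f(\xi))$. The class of $\lambda_2$ in $H^1(U_C,\hO(1))$ is $h\,[f]$. Pulling this equality back to that point, we get $h(\xi)\,[f(\xi)]=0$ in $H^1(G_{F'},C_{F}(1))$. This contradicts Lemma \ref{lem: kummer}.
\end{proof}

\begin{lemma}\label{lem: unique}
Let $M\subset C$ be a valued field with $\delta(M)>0$. Then $\varprojlim Y(M)$ has at most one element.
\end{lemma}

\begin{proof}
Suppose it has two. After replacing $X$ by a neighbourhood, we may assume that their images $x,x'\in X(M)$ are distinct. Let $z\in M(X)$ be a local parameter at $x$. For a small radius $\varrho\notin p^{\Q}$, the function $z$ identifies a neighbourhood $W$ of $x$ in $X_M^{\an}$, not containing $x'$, with the closed disc of radius $\varrho$. Let $\xi$ be the Gauss point of $W$. We claim that
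\begin{itemize}
\item for every $Y$, there is $\eta\in Y_M^{\an}$ above $\xi$ with $\delta(\cH(\eta))\ge\delta(M)$.
\end{itemize}
Grant this, and let $\xi_0\in X^{\an}$ be the image of $\xi$. It is not of type $1$, because $|z(\xi)|\notin p^{\Q}$. The fibres of the sets $B_Y(\delta(M))$ over $\xi_0$ are finite, and nonempty by the claim. So their inverse limit is nonempty, which contradicts Lemma \ref{lem: type one}.

To prove the claim, let $y,y'\in Y(M)$ be the two given points. Both induce the homomorphism $s|_{G_M}\colon G_M\to\Pi_Y$. Hence the Kummer class of $y-y'$ in $H^1(M,J_Y[p])$ is zero, that is, $y-y'\in pJ_Y(M)$. As $Y(M)\neq\emptyset$, we have $J_Y(M)=\Pic^0(Y_M)$. So there are $\varphi\in M(Y)^\times$ and a divisor $D$ with
\[ \operatorname{div}\varphi=y-y'+pD. \]

For a nonzero element $u$ of a finite extension of $\cH(\xi)$, define $\ord(u)\in\Q$ by $|u|\in p^{\Q}\varrho^{\ord(u)}$. It is an integer when $u\in\cH(\xi)$. Let $N\varphi\in M(X)$ be the norm of $\varphi$. By Weierstrass preparation, $\ord(N\varphi(\xi))$ is the degree of the part of $\operatorname{div}N\varphi$ lying in $W$, so it is congruent to $1$ modulo $p$. On the other hand, it is the sum over the points $\eta$ above $\xi$ of the integers
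\[ m_\eta=\ord\bigl(N_{\cH(\eta)/\cH(\xi)}\varphi(\eta)\bigr)=[\cH(\eta):\cH(\xi)]\,\ord(\varphi(\eta)). \]
Choose $\eta$ with $p\nmid m_\eta$, and view $M(Y)$ as a subfield of $E=\cH(\eta)$.

Let $u\in M(Y)^\times$ with $\ord(u)\neq0$. Since $|u|\notin p^{\Q}$, the closure $M_u$ of $M(u)$ in $E$ consists of the series $\sum_{i\in\Z}a_iu^i$ with $|a_i||u|^i\to0$, with the absolute value $\max_i|a_i||u|^i$. Define $C_u$ in the same way over $C$. Then
\[ E\otimes_{M_u}C_u=\prod_{\eta'}\cH(\eta'), \]
where $\eta'$ runs over the points of $Y_C^{\an}$ above $\eta$. Write the value group of $\cH(\eta')$ as $p^{\Q}\varrho^{\Z/e_{\eta'}}$, with $e_{\eta'}$ a positive integer. The field $C_u$ has algebraically closed residue field, and its finite extensions have no defect \cite[Cor.\ 6.3.4]{Tem10}. So $[\cH(\eta'):C_u]$ is the index of the value groups, and
\[ [E:M_u]=\pm\ord(u)\sum_{\eta'}e_{\eta'}. \]
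We apply this to $u=z$, for which $M_z=\cH(\xi)$ and $\ord(z)=1$, and to $u=\varphi$. We find that $[E:M_\varphi]=\pm m_\eta$ is prime to $p$. By Lemma \ref{lem: delta}(2), $\delta(E)=\delta(M_\varphi)$. The same lemma, applied with $A=1$ to the map $\sum a_i\varphi^i\mapsto a_0$, gives $\delta(M_\varphi)\ge\delta(M)$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: rational}]
Let $M$ be the completion of $\bigcup_Y\cH(\xi_Y)$, so that $\delta(M)\ge r$. By Lemma \ref{lem: type one}, $\cH(\xi_X)$ embeds in $C$ over $K$, and hence so does $M$. Our system thus comes from an element $\wt x\in\varprojlim Y(M)$ with $M\subset C$.

Let $\sigma\in G$, and let $M'$ be the closure of $M\cdot\sigma(M)$. Then $\delta(M')>0$ by Corollary \ref{cor: compositum}. Both $\wt x$ and $\sigma\wt x$ belong to $\varprojlim Y(M')$, so they are equal by Lemma \ref{lem: unique}. Since $C^G=K$, we get $\wt x\in\varprojlim Y(K)$. Uniqueness is Lemma \ref{lem: unique} for the field $K$.
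\end{proof}

\begin{proof}[Proof of Theorem \ref{thm intro} and Corollary \ref{cor intro}]
Suppose $s$ is geometric. Then every neighbourhood has a $K$-point, so (4) holds. If $s$ comes from $y_0\in Y(K)$ and $y\neq y_0$, then $E_y$ is isomorphic to $H^1((Y\setminus\{y,y_0\})_{\Kbar},\Qp(1))$, while $E_{y_0}$ is split. These representations are de Rham by \cite{Fal89}. So (1) implies (2), and (2) implies (3).

Each of (3) and (4) excludes case (B) of Theorem \ref{thm main}, so each implies (A). Thus $s$ is geometric. Every point giving $s$ is the image of an element of $\varprojlim Y(K)$, so the point is unique.

For the corollary, let $Y$ be a neighbourhood and choose $m$ with $\Phi^m(\Delta)\subset\Delta_Y$. Then $\Phi^{m+n}(\Delta)\subset\Phi^n(\Delta_Y)\subset\Delta_{Y_n}$. So $Y_n(L_{m+n})\neq\emptyset$ for all $n$, and (4) holds.
\end{proof}

We finish with the two extensions announced in the introduction.

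\begin{cor}\label{cor: affine}
Let $s$ be a section of the geometrically pro-$\Sigma$ fundamental group of an affine hyperbolic curve $X^\circ$ over $K$. Let $Y$ run over the smooth compactifications of its neighbourhoods which have genus at least $2$, and let $s_Y$ be the induced section of $Y$. Then $s(G)$ lies in a decomposition group of a rational point or a rational cusp of $X^\circ$ if and only if every $s_Y$ is Hodge--Tate.
\end{cor}

\begin{proof}
These $Y$ are cofinal, so the first condition means that $\varprojlim Y(K)\neq\emptyset$. If it holds, then every $s_Y$ is geometric, because the neighbourhoods of $s_Y$ occur in the system. Conversely, if every $s_Y$ is Hodge--Tate, then it comes from a unique point of $Y(K)$. By uniqueness these points are compatible.
\end{proof}

\begin{cor}\label{cor: imperfect}
Allow the residue field of $K$ to be imperfect. Suppose there is a constant $d$ such that every neighbourhood of $s$ has a point over a finite extension $L/K$ with $d(L)\le d$. Then $s$ is geometric. In particular, this applies if every neighbourhood has index prime to $p$.
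\end{cor}

\begin{proof}
Adjoin to $K$ compatible systems of $p$-power roots of lifts of a $p$-basis of $k$, and let $K'\subset C$ be the closure of the resulting field. It is discretely valued with perfect residue field. The curves $Y_{K'}$ are cofinal among the neighbourhoods of $s|_{G_{K'}}$. In this proof, $\delta$ is taken relative to $K'$.

Let $Z_Y\subset Y_C^{\an}$ be the closure of the set of $y\in Y(\Kbar)$ with $d(K(y))\le d$. These sets are compact, nonempty and $G$-stable, so $Z=\varprojlim Z_Y$ is nonempty and $G$-stable. For $L/K$ finite, $\cO_L\otimes_{\cO_K}\cO_{K'}$ is an order in $L\otimes_KK'$, and comparing its trace dual with that of the maximal order gives $v(\fD_{LK'/K'})\le d(L)$. By Lemmas \ref{lem: different} and \ref{lem: closed}, $Z_Y$ therefore maps into $B_{Y_{K'}}(\delta(K')p^{-d})$. By Proposition \ref{prop: rational}, $Z$ consists of the single element of $\varprojlim Y(K')$. This element is fixed by $G$, and $C^G=K$ by \cite{Ax70}, so it lies in $\varprojlim Y(K)$.
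\end{proof}

\end{document}
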